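\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Tt}{\mathcal{T}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Hybrid subconvexity for twists of self-dual $\mathrm{GL}(3)$ $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove subconvexity bounds for Dirichlet twists of self-dual $\mathrm{GL}(3)$ $L$-functions that are uniform in the height and the modulus. The modulus may be any power of a fixed prime, any smooth number, or any integer up to a power of the height.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about twists of a self-dual Hecke--Maass cusp form $\phi$ for $\mathrm{SL}(3,\Zz)$ by a primitive character $\chi$ of conductor $q$. Put $T=1+|t|$. If $q$ is a power of a prime $p$, we show that
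$$
L(1/2+it,\phi\times\chi)\ll_{\phi,p,\epsilon}(qT)^{\epsilon}\big((qT)^{13/23}+q^{23/40}T^{1/2}\big).
$$
The bound $(qT)^{13/23+\epsilon}$ also holds for every modulus $q\le T^{6/17}$.

For $q=1$, Li \cite{Li} obtained the exponent $11/16$. It was lowered to $2/3$ by McKee, Sun and Ye \cite{MSY}, to $5/8$ by Nunes \cite{Nunes}, to $3/5$ by Lin, Nunes and Qi \cite{LNQ}, and to $4/7$ by Dasgupta, Leung and Young \cite{DLY}. Blomer \cite{Blomer} proved the bound $q^{5/8+\epsilon}$ for quadratic characters of prime conductor, and Nunes predicted the hybrid bound $(qT)^{5/8+\epsilon}$. Ganguly, Humphries, Lin and Nunes \cite{GHLN} then proved $q^{5/8+\epsilon}T^{3/5+\epsilon}$ for all $q$. They reached $(qT)^{3/5+\epsilon}$ when $T\ge q^{1/4}$ or when $q$ has a suitable coprime factorization, which prime powers lack.

All these results come from a first moment of $\mathrm{GL}(3)\times\mathrm{GL}(2)$ central values, which are non-negative by a theorem of Lapid \cite{Lapid}. So do ours.

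\subsection{Statement of the main result}

Let $1\le\Delta\le T$ and let $\ell$ be a positive integer coprime to $q$. Define
\begin{multline*}
\Mm_{\chi,\ell}(T,\Delta)=\sum_{|t_f-T|\le\Delta}\frac{L(1/2,\phi\times f\times\chi)}{L(1,\operatorname{ad}f)}\\
+\sum_{\chi'}\int_{||t|-T|\le\Delta}\left|\frac{L(1/2+it,\phi\times\chi\chi')}{L(1+2it,(\chi\chi')^2)}\right|^2dt .
\end{multline*}
Here $f$ runs over the Hecke--Maass newforms of weight $0$, level dividing $q\ell$ and nebentypus $\bar\chi^2$, and $\chi'$ runs over the primitive characters whose conductor squared divides $\ell$. For $q=\ell=1$ this is the moment of \cite[Theorem 1.1]{Nunes} with its spectral weights. It is bounded there by $\Delta T^{5/4+\epsilon}$.

\begin{thm}\label{main}
We have
$$
\Mm_{\chi,\ell}(T,\Delta)\ll(q\ell T)^{\epsilon}\Big(q\ell\Delta T+\ell^{1/2}\Delta\Big(\frac{qT}{\Delta}\Big)^{\vartheta}\Big)
$$
in each of the following cases:
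\begin{enumerate}
\item[(a)] $q\le(T/\Delta)^{3/7}$ and $\vartheta=23/20$;
\item[(b)] $q$ is a power of a prime $p\le y$ and $\vartheta=23/20$;
\item[(c)] all prime factors of $q$ are at most $y$ and $\vartheta=7/6$.
\end{enumerate}
The implied constant depends on $\phi$ and $\epsilon$, and in {\rm(b)} and {\rm(c)} polynomially on $y$.
\end{thm}

This should be compared with $\vartheta=5/4$ for general $q$ in \cite{GHLN}, and with $\vartheta=7/6$ for $q=\ell=1$ in \cite{DLY}.

\begin{cor}\label{subconv}
Let $\mathcal L=|L(1/2+it,\phi\times\chi)|^2$ and $T=1+|t|$, or let $\mathcal L=L(1/2,\phi\times f\times\chi)$ and $T=1+t_f$, where $f$ has level dividing $q$, nebentypus $\bar\chi^2$ and $t_f\ge0$. Then
$$
\mathcal L\ll(qT)^{\epsilon}\times\begin{cases}
(qT)^{26/23}&\text{if }q\le T^{6/17},\\
p^{O(1)}\big((qT)^{26/23}+q^{23/20}T\big)&\text{if }q=p^n,\\
y^{O(1)}(qT)^{8/7}&\text{if $q$ is squarefree and $y$-smooth.}
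\end{cases}
$$
\end{cor}

For fixed $t$, the exponent of $q$ in the bound for $L(1/2+it,\phi\times\chi)$ thus drops from $5/8$ to $23/40$ for powers of a fixed prime, and from $3/5$ to $4/7$ for smooth squarefree moduli.

The new input is an estimate for the second moment
$$
\Ss(q,U)=\sum_{\psi\bmod q}\int_{-U}^{U}|L(1/2+it,\phi\times\psi)|^2dt,
$$
for which the large sieve gives $(qU)^{3/2+\epsilon}$.

\begin{thm}\label{second}
Let $U\ge1$ and $X=qU$. Then
$$
\Ss(q,U)\ll X^{\epsilon}\times\begin{cases}
X^{13/10}+q^{1/2}X^{23/20}&\text{{\rm(a)} for all }q,\\
y^{O(1)}X^{13/10}&\text{{\rm(b)} if $q$ is a power of a prime }p\le y,\\
y^{O(1)}X^{4/3}&\text{{\rm(c)} if $q$ is $y$-smooth.}
\end{cases}
$$
\end{thm}

\subsection{The limit of the method}

The best one can hope for in Theorem \ref{main} is $\vartheta=1$, which would give the Weyl exponent $1/2$. We have not been able to prove this for individual moduli, and we gain nothing when $q$ is a large prime and $T$ is bounded. For almost all moduli, however, the optimal bound follows quickly from the classical large sieve.

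\begin{prop}\label{almostall}
Let $\sigma>0$. For all but $O(Q^{1-\sigma+\epsilon})$ moduli $q\le Q$, we have $\Mm_{\chi,1}(T,\Delta)\ll Q^{1+\sigma/2+\epsilon}\Delta T$ for every primitive $\chi$ modulo $q$ and all $1\le\Delta\le T\le Q$.
\end{prop}

\subsection{Outline of the proof}

The reciprocity formula of \cite{GHLN} reduces Theorem \ref{main} to Theorem \ref{second}. Take $q=1$ for the moment. A Farey dissection of order $C=X^{7/10}$ and the Voronoi formula bound the second moment roughly by $X^{1/10}$ times an average over $\nu$ of
$$
\sum_{k\sim K}\sum_{c\sim C}\frac1c\Big|\sum_{n\le X^{9/10}}\frac{A(n,1)}{\sqrt n}\,e\big(2\sqrt{n/\nu}\big)S(\bar k,n;c)\Big|^2,\qquad K=X^{1/5}.
$$
Here $\nu=c^3\beta$, and $\beta$ is the distance to the Farey fraction. We fix $\nu$ rather than $\beta$, so that the oscillating factor becomes part of the coefficients. What remains is a large sieve inequality for Kloosterman sums.

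As in the work of Aggarwal, Leung and Munshi \cite{ALM} and in \cite{DLY}, we approach this inequality by duality, Poisson summation and reciprocity. We keep the sum over $k$ inside the norm, a possibility that is discussed but not pursued in \cite{DLY}. We also lengthen the sum over $n$ by positivity, a device used for instance by Heath-Brown \cite{HB}. Each dual frequency $r$ then produces the kernel
$$
e\Big(\frac{c_2\bar c_1}{rk_1}+\frac{c_1\bar c_2}{rk_2}\Big).
$$
We estimate it by Weil's bound modulo $r(k_1,k_2)$ and by the additive large sieve for the remaining denominators.

For general $q$ the argument $\bar k$ becomes $q\bar k$, and reciprocity leaves an archimedean phase of size $q/(rk)$. When $q$ factors we make this phase small by carrying out both steps, the fixing of $\nu$ and the lengthening, at the primes dividing $q$ as well.

\section{Preliminaries}

We write $n\sim N$ for $N<n\le2N$. All parameters are bounded by fixed powers of $X$, and $F\prec G$ means $F\ll X^\epsilon G$ for every $\epsilon>0$. Implied constants may depend on $\phi$, on $\epsilon$ and polynomially on $y$. In case (a) we put $y=1$. A quantity is negligible if it is $O_J(X^{-J})$ for all $J$, and such terms are omitted.

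\subsection{The first moment}

The following lemma is what the proof of \cite[Theorem 1.2]{GHLN} gives when the second moment is left unspecified; see \cite[\S1.2.1 and \S1.4]{GHLN}.

\begin{lem}\label{recip}
Let $U_0=T/\Delta$, and suppose that $\Ss(q,U)\le\Sigma\,(U/U_0)^{3/2}$ for all $U\ge U_0$. Then
$$
\Mm_{\chi,\ell}(T,\Delta)\ll(q\ell T)^\epsilon\big(q\ell\Delta T+(q\ell\Delta T\,\Sigma)^{1/2}\big).
$$
\end{lem}

In that proof the dual moment is a sum over $\psi$ modulo $q$ of integrals of $L(1/2+it,\phi\times\psi)L(1/2-it,\bar\psi)$, with a weight concentrated on $|t|\le U_0$. After the Cauchy--Schwarz inequality, the first factor enters only through $\Ss(q,U)^{1/2}$.

\subsection{The coefficients and the Voronoi formula}

Let $A(m,n)$ be the Hecke eigenvalues of $\phi$. The Hecke relations and the Rankin--Selberg bound give
\begin{equation}\label{RS}
\sum_{n\le x}|A(1,n)|^2\ll x,\qquad\sum_{m,n\le x}\frac{|A(m,n)|^2}{mn}\ll x^\epsilon .
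\end{equation}
We use the formula of Miller and Schmid \cite{MS} in the form of \cite[\S2.2]{GHLN}. A tilde denotes the Mellin transform.

\begin{lem}\label{voronoi}
For $F\in C_c^\infty(0,\infty)$ and $(c,d)=1$,
$$
\sum_nA(1,n)e\Big(\frac{\bar dn}c\Big)F(n)=c\sum_\pm\sum_{n_1\mid c}\sum_{n_2\ge1}\frac{A(n_2,n_1)}{n_1n_2}S\Big(\pm d,n_2;\frac c{n_1}\Big)F^\pm\Big(\frac{n_1^2n_2}{c^3}\Big),
$$
where $F^\pm(x)=\frac1{2\pi i}\int_{(1/2)}\tilde F(s)G^\pm(1-s)x^sds$. The functions $G^\pm(s)$ depend only on $\phi$, are holomorphic for $\operatorname{Re}s\ge1/2$, and satisfy $G^\pm(\sigma+it)\ll_\sigma(1+|t|)^{3\sigma-3/2}$ there.
\end{lem}

\subsection{Two classical estimates}

\begin{lem}\label{LS}
Let $R,Y\ge1$. Let the points $\alpha_i$ be $R^{-1}$-spaced modulo $1$, and let $x_m=x_0+mh$ with $h>0$. Then
$$
\sum_i\int_{-Y}^{Y}\Big|\sum_{0<x_m\le L}a_me(m\alpha_i)x_m^{it}\Big|^2dt\ll\Big(RY+\frac Lh\Big)\sum_m|a_m|^2 .
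$$
\end{lem}

\begin{proof}
By Gallagher's lemma \cite{Gallagher}, each integral is
$$
\ll Y^2\int_0^\infty\Big|\sum_{z<x_m\le z\exp(1/Y)}a_me(m\alpha_i)\Big|^2\frac{dz}z .
$$
The inner sum has $O(1+L/(hY))$ terms. Now apply the additive large sieve.
\end{proof}

\begin{lem}\label{weil}
Let $p\nmid aa'$. Convolution with $t\mapsto e((at+a'\bar t)/p^j)$ on $(\Zz/p^j\Zz)^\times$ has operator norm at most $2p^{1/2}$ if $j=1$, and at most $2p^{j-1}$ if $j\ge2$.
\end{lem}

\begin{proof}
The eigenvalues are the sums $\sum_t\psi(t)e((at+a'\bar t)/p^j)$, so the case $j=1$ is Weil's bound. For $j\ge2$, replace $t$ by $t(1+p^{j-1}u)$ and average over $u$ modulo $p$. Only those $t$ survive for which $at-a'\bar t$ has a prescribed value modulo $p$. They lie in at most two classes modulo $p$.
\end{proof}

\section{Initial steps for Theorem \ref{second}}\label{initial}

The bounds of Theorem \ref{second} increase with $q$, and their hypotheses pass to divisors of $q$. We may therefore restrict to primitive $\psi$. Apply the approximate functional equation \cite[Theorem 5.3]{IK}, a dyadic partition and Mellin inversion. After enlarging $U$ by a factor $X^\epsilon$, we are left with
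$$
\frac1N\sideset{}{^*}\sum_{\psi\bmod q}\int_{-U}^{U}\Big|\sum_nA(1,n)\psi(n)n^{-it}w\Big(\frac nN\Big)\Big|^2dt,\qquad N\le X^{3/2},
$$
where $w$ is a fixed smooth function supported in $[1,2]$.

We pass to additive characters modulo $q$ by means of Gauss sums. For the integral over $t$ we use duality. If $\|v\|_{L^2[-U,U]}=1$ and $w_1$ is a fixed bump function equal to $1$ on $[1,4]$, then $x\mapsto w_1(x/N)\int v(t)x^{-it}dt$ has $L^2$-norm $O(N^{1/2})$, and its Fourier transform is negligible at frequencies exceeding $UX^\epsilon/N$. Enlarging $U$ once more, it suffices to bound
$$
I=\sideset{}{^*}\sum_{a\bmod q}\int_{|\gamma|\le U/N}\Big|S\Big(\frac aq+\gamma\Big)\Big|^2d\gamma,\qquad S(\alpha)=\sum_nA(1,n)e(n\alpha)w\Big(\frac nN\Big).
$$

Put $H=X^{1/10}$ in cases (a) and (b), and $H=1$ in case (c). Apart from the second term in (a), our goal is $I\prec I_0$, where
$$
I_0=X^{4/3}H^{-1/3}.
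$$
Parseval's identity and \eqref{RS} give $I\ll N+X$. So we may assume that $X$ is large and $N\ge I_0$, and then the intervals of integration are disjoint modulo $1$. In case (a) we may also assume that $q\le X^{7/10}$, that is, $H\le U^{1/3}$.

\subsection{The Farey dissection}

In case (b), if $H\ge U^{1/3}$, let $\delta$ be the largest power of $p$ not exceeding $HU^{-1/3}$. In all other situations let $\delta=1$. Put
$$
Q=(N/H)^{1/2},\qquad Z=QH=N/Q,\qquad K_0=X/Z .
$$
In every case
\begin{equation}\label{delta}
1\le H/\delta\ll U^{1/3}.
\end{equation}
The parameter $\delta$ plays the part of Munshi's conductor lowering device \cite{Munshi}.

For each $\alpha=a/q+\gamma$, Dirichlet's theorem gives a reduced fraction $j^*/c^*$ with $c^*\le Q$ and $|\delta\alpha-j^*/c^*|\le1/(c^*Q)$. Write $j^*/(\delta c^*)=j/c$ in lowest terms and $\alpha=j/c+\beta$. Then $c\mid\delta c^*$ and $|\beta|\le1/(\delta c^*Q)$. When $|\beta|\le1/N$, we add $3/N$ to both $\beta$ and $\gamma$ and replace $w(x)$ by $w(x)e(-3x)$. We may then suppose that $N|\beta|\sim Y$, with
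\begin{equation}\label{cY}
Y\ge1,\qquad c^*Y\ll Z/\delta,\qquad cY\ll Z .
\end{equation}

Let $\mathcal P$ be the set of primes $p\mid q$ with $p\le y$ and $3v_p(c)\le v_p(q)$. Write $c=fc'$, where $f$ is the $\mathcal P$-part of $c$. Put
$$
B=q/f^3,\qquad G=(c',q),\qquad k=jq/f-ac'=qc'(\gamma-\beta),
$$
and let $D$ be the $\mathcal P$-part of $B$. If $d$ is the inverse of $j$ modulo $c$, then
\begin{equation}\label{cong}
(d\bar f^2)k\equiv B\pmod{c'},\qquad G\mid(B,k),\qquad(D,c'k)=1 .
\end{equation}

The numbers $f,B,G,D$ depend only on $(c,q)=fG$. We split $I$ into $O(X^\epsilon)$ pieces $I'$ by fixing $(c,q)$, the signs of $\beta$ and $k$, and the dyadic ranges $c'\sim C$, $N|\beta|\sim Y$ and $|k|\sim K$. The terms with $k=0$ form pieces of their own.

\subsection{Applying the Voronoi formula}

By Mellin inversion,
$$
w\Big(\frac xN\Big)e(\beta x)=\frac1{2\pi}\int\tilde w(iu)(N|\beta|)^{iu}F_u(|\beta|x)\,du,
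$$
where $F_u(x)=w_1(x/Y)x^{-iu}e(x\operatorname{sgn}\beta)$. By the Cauchy--Schwarz inequality we may fix $u\prec1$, as well as the sign $\pm$ in Lemma \ref{voronoi}. Write
$$
F_u^\pm(x)=x^{1/2}\Psi(x),\qquad\Psi(x)=\int\hat\Psi(t)x^{it}dt .
$$
The first and second derivative tests give $\hat\Psi(t)\ll1$. Integration by parts shows that $\hat\Psi(t)$ is negligible and rapidly decreasing for $|t|>YX^\epsilon$. Hence
\begin{equation}\label{Psi}
\int_0^\infty|\Psi(x)|^2\frac{dx}x\prec Y .
\end{equation}
Moving the contour to the left shows that $\Psi(x)$ is negligible and rapidly decreasing for $x>Y^2X^\epsilon$.

We now change variables from $\beta$ to $\nu=c^3|\beta|$, and apply the Cauchy--Schwarz inequality to the sum over $n_1\mid c$. This gives
\begin{equation}\label{dual}
I'\prec\sum_{n_1}\int_0^\infty\sum_{\substack{(c,d)\in\Ff_\nu\\n_1\mid c}}\frac1c\bigg|\sum_{n_2\le M/n_1^2}\frac{A(n_2,n_1)}{\sqrt{n_2}}\Psi\Big(\frac{n_1^2n_2}\nu\Big)S\Big(\pm d,n_2;\frac c{n_1}\Big)\bigg|^2\frac{d\nu}\nu .
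\end{equation}
Here $\Ff_\nu$ is the set of pairs $(c,d\bmod c)$ that occur in the piece with the given value of $\nu$, and
$$
M=X^\epsilon(fCY)^3/N\prec Z^3/N\le X^{9/10}.
$$
Each member of $\Ff_\nu$ comes with an integer $k$, and $|k|c'^2=qf^{-3}\nu|1-\gamma/\beta|$. So if $k\ne0$, the quantity $\log(|k|c'^2)$ varies over $\Ff_\nu$ by at most
\begin{equation}\label{eta}
\eta\asymp\min(1,U/Y).
\end{equation}

\subsection{Small moduli}

In \eqref{dual}, extend the sum to all $d$ modulo $c$ and all $c\sim fC$ divisible by $fG$. Apply Plancherel's theorem in $\nu$ and in $d$. The Kloosterman sums are replaced by $e(n_2x/(c/n_1))$, where the reduced fractions $x/(c/n_1)$ are spaced by $\gg n_1G/(fC^2)$. Lemma \ref{LS} and \eqref{RS} give
\begin{equation}\label{easy}
I'\prec M+fC^2Y/G\ll M+ZC/G .
\end{equation}

This is acceptable if $k=0$, because then $c=q$ and $c'=G$. It is also acceptable if $\delta>1$ and $\mathcal P$ is empty. Indeed, in that case $C\le\delta Q$ and $G>q^{1/3}$, so $ZC/G\le NHX^{-1/3}\le X^{19/15}$.

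In all remaining cases $c'\mid c^*$. By \eqref{delta}, \eqref{cY} and \eqref{easy}, we may assume from now on that $k\neq0$ and
\begin{equation}\label{ranges}
I_0/Z\le C\le Q,\qquad fCY\ll Z,\qquad CY\ll QU^{1/3}.
\end{equation}
Since $K\ll qC(U+Y)/N$ and $X/N=K_0/Q$, it follows that
\begin{equation}\label{ranges2}
K\ll K_0,\qquad\eta K\ll K_0C/Q,\qquad BM\prec K_0Q^2 .
\end{equation}

\section{Treatment of the exponential sum}

In this section and in \S\ref{sieve} the notation is independent of Section \ref{initial}. Let $g=(c_1,c_2)$ and $c_i=gc_i'$. Poisson summation will produce the sum
$$
\Tt_r(d_1,d_2)=\sum_{x_1,x_2}e\Big(\frac{d_1\bar x_1}{c_1}-\frac{d_2\bar x_2}{c_2}\Big),
$$
taken over units $x_i$ modulo $c_i$ with $x_1c_2'-x_2c_1'\equiv r\pmod{gc_1'c_2'}$. A change of variables shows that
\begin{equation}\label{scale}
\Tt_r(d_1,d_2)=\Tt_{Er}(Ed_1,Ed_2)\qquad\text{if }(E,c_1c_2)=1 .
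\end{equation}

We need the following reciprocity formula. Similar decompositions occur in the study of $\mathrm{GL}(3)$ Kloosterman sums \cite{BB}.

\begin{lem}\label{expsum}
For $s\ne0$ we have
$$
\Tt_s(d_1,d_2)=e\Big(\frac{d_1c_2'}{sc_1}+\frac{d_2c_1'}{sc_2}\Big)\sum_{h\mid g}\mu(h)\Phi_h,
$$
where
$$
\Phi_h=\sideset{}{^*}\sum_{\substack{t\bmod gs\\tc_1'\equiv c_2'\ (hs)}}e\Big(-\frac{d_1t+d_2\bar t}{gs}\Big).
$$
\end{lem}

\begin{proof}
For rational $x$ we have $e(x)=\prod_pe_p(x)$, where $e_p(x)$ is the exponential of the $p$-adic fractional part of $x$. Both sides factor over the primes, and we compare the factors.

Let $p\nmid g$. If $p\nmid c_1c_2$, both factors equal $1$. If $p\mid c_1$ and $p\mid s$, both vanish. If $p\mid c_1$ and $p\nmid s$, both equal $e_p(d_1c_2'/(sc_1))$. The case $p\mid c_2$ is symmetric.

Let $p\mid g$. Each solution of the congruence lifts to $p$-adic units with $x_1c_2'-x_2c_1'=s$. Two exact solutions differ by $z(c_1',c_2')$ with $z\in\Zz_p$, and they represent the same residue classes if and only if $g\mid z$. The map $(x_1,x_2)\mapsto t=x_2/x_1$ is a bijection from the exact solutions to the units $t$ with $v_p(c_2'-tc_1')=v_p(s)$. It sends two solutions as above to values of $t$ that differ by a unit times $sz$. The sum therefore runs over such $t$ modulo $gs$. Moreover
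$$
\frac1{x_1c_1}=\frac{c_2'}{sc_1}-\frac t{gs},\qquad-\frac1{x_2c_2}=\frac{c_1'}{sc_2}-\frac1{tgs}.
$$
The sum over $h$ detects the condition on the valuation.
\end{proof}

\section{The large sieve and end of the proof}

\subsection{A large sieve inequality for Kloosterman sums}\label{sieve}

Let $B\ne0$ be an integer and let $0<\eta\ll1$. By a \emph{family with numerator $B$} we mean a set $\Ff$ of distinct pairs $(c,d)$, with $c\sim C$ and $d\in(\Zz/c\Zz)^\times$, each equipped with an integer $k\sim K$ such that $dk\equiv B\pmod c$. We require that $\log(kc^2)$ vary by at most $\eta$ over $\Ff$. Let $\Lambda(\Ff,M)$ be the least constant such that, for all $(a_n)$,
$$
\sum_{(c,d)\in\Ff}\frac1c\Big|\sum_{n\le M}a_nS(d,n;c)\Big|^2\le\Lambda(\Ff,M)\sum_{n\le M}|a_n|^2 .
$$

The equation $dk-\xi c=B$ defines a class $\xi$ modulo $k$. We call $\Ff$ \emph{reduced} if $(\xi,k)=1$ for all its members. In that case
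\begin{equation}\label{gcd}
(c,k)=(B,k).
\end{equation}
Write $k=b_0b_1k'$, where $b_0\mid B^\infty$, the factor $b_1$ is squarefull and coprime to $B$, and $k'$ is squarefree and coprime to $Bb_1$. We say that $\Ff$ has \emph{type} $b$ if $b_0b_1=b$ for all its members. We denote by $\rho$ the product of the primes dividing $b_1$.

\begin{lem}\label{key}
For a reduced family of type $b$,
$$
\Lambda(\Ff,M)\prec M+\frac{CK^2}{b\rho}\Big(\frac C{M^{1/2}}+\eta\Big(\frac{|B|}K\Big)^{1/2}\Big)+\frac C\rho\Big(\frac{bM}K\Big)^{1/2}.
$$
\end{lem}

\begin{proof}
\emph{Step 1: Poisson summation.} Let $W\ge0$ be an even Schwartz function with $W\ge1$ on $[-1,1]$ and $\hat W$ supported in $[-1,1]$. By duality it is enough to bound
\begin{equation}\label{poisson}
\frac1C\sum_{n\in\Zz}W\Big(\frac nM\Big)\Big|\sum_{v\in\Ff}z_vS(d,n;c)\Big|^2=\frac MC\sum_{v_1,v_2}z_{v_1}\bar z_{v_2}\sum_r\hat W\Big(\frac{Mgr}{c_1c_2}\Big)\Tt_r(d_1,d_2),
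\end{equation}
where $v=(c,d)$, $g=(c_1,c_2)$ and $\sum|z_v|^2=1$. If $r=0$, then $c_1=c_2$ and $x_1=x_2$. By orthogonality modulo $c_1$, these terms contribute $O(M)$. The other terms have $0<|r|\le4R/g$, where $R=C^2/M$.

Fix $g$, $r$ and $\kappa=(k_1',k_2')$. Put
$$
E=\kappa b_1,\qquad s=Er,\qquad l_i=k_i'/\kappa,\qquad g_0=(B,b_0).
$$
By \eqref{gcd}, $g_0\mid g$ and $(E,c_1c_2)=1$. We apply \eqref{scale} and Lemma \ref{expsum}, and fix $h\mid g$. The sum $\Phi_h$ vanishes unless $(c_1'c_2',hs)=1$, and we make this condition part of its definition.

We remove the condition $(c_1',c_2')=1$ by M\"obius inversion, which restricts $z$ to $gg'\mid c$ for a new variable $g'$. We separate $c_1$ and $c_2$ in $\hat W$ by Mellin inversion, at a bounded cost. Call the resulting bilinear form $\mathcal B$. It involves only those $v$ with $gg'\mid c$ and $\kappa\mid k'$, and it retains the condition $(l_1,l_2)=1$.

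\emph{Step 2: lines.} For each such $v$ there is a unique integer $d^*\equiv Ed\pmod c$ with
\begin{equation}\label{line}
d^*b_0l-\xi^*c=B,\qquad0\le\xi^*<b_0l .
\end{equation}
The fraction $\theta=\xi^*/(b_0l)$ is reduced and determines $k$. Since $(g,b_0l)=g_0$, the solutions of \eqref{line} with given $\theta$ and with $c=gc'$ are
$$
c'=c_0'+m\,b_0l/g_0,\qquad d^*=d_0^*+m\,\xi^*g/g_0\qquad(m\in\Zz).
$$
We index $z$ by the pairs $(\theta,m)$. By \eqref{line}, the kernel of $\mathcal B$ is
\begin{equation}\label{kernel}
\Phi_h\cdot e\Big(\frac{c_2'\theta_1+c_1'\theta_2}s\Big)\,e\Big(\frac B{gr}\Big(\frac{c_2}{k_1c_1}+\frac{c_1}{k_2c_2}\Big)\Big),
\end{equation}
where $\Phi_h$ is formed with $d_1^*$ and $d_2^*$.

\emph{Step 3: the periodic factor.} Put $g_1=g_0/(g_0,h)$ and $h_1=h/(g_0,h)$. For fixed $\theta_1,\theta_2$, the function $\Phi_h$ has period $P=g_1h|s|$ in each of $m_1,m_2$. We bound its norm as a $P\times P$ matrix. By the Chinese remainder theorem it is a tensor product of local matrices.

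Consider first the factor belonging to the primes dividing $g$. Let $r_g=(r,g^\infty)$, which is also $(s,g^\infty)$. Split this factor into $(hr_g)^2$ blocks by writing $m_i=u_i+hr_gy_i$, with $y_i$ modulo $g_1$. Within a block, $t$ runs modulo $gr_g$ through a fixed class modulo $hr_g$. The summand is a unimodular function of $t$ times
$$
e\big((\lambda_1ty_1+\lambda_2\bar ty_2)/g_1\big),
$$
where $\lambda_i$ is a unit multiple of $h_1\xi_i^*$, and so is a unit modulo $g_1$. Each class modulo $g_1$ contains at most $gr_g/[hr_g,g_1]$ values of $t$. By orthogonality, the block has norm at most
$$
\frac{g_1gr_g}{[hr_g,g_1]}=\frac gh\big((g_0,h)r_g,\,g_1\big)\le\frac gh(g_0r_g)^{1/2}.
$$
So the whole factor has norm at most $g\,g_0^{1/2}r_g^{3/2}\le(gr_g)^{3/2}$.

Now let $p\nmid g$ and $p^j\,\|\,s$. The local matrix has size $p^j$ and entries of modulus at most $1$, so its norm is at most $p^j$. Suppose also that $p\nmid Bl_1l_2$. Then we may index the matrix by $c_1',c_2'$ modulo $p^j$, and $t\equiv c_2'/c_1'$. By \eqref{line},
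$$
d_1^*t+d_2^*\bar t\equiv\overline{b_0l_1}\,(Bt+\xi_1^*gc_2')+\overline{b_0l_2}\,(B\bar t+\xi_2^*gc_1')\pmod{p^j}.
$$
Up to diagonal unitary factors, this is the operator of Lemma \ref{weil}. Up to a factor $2$ for each prime, we thus save $p$ when $p\mid b_1$. We save $p^{1/2}$ when $p\mid\kappa$, and also when $p\mid r$ and $p\nmid gBk_1k_2$.

Let $r^*$ be the product of the primes $p\,\|\,r$ with $p\nmid gBb$, and put $\omega_r(k)=(r,k')\,(r_g|r|/r^*)^{1/2}$. We have shown that
\begin{equation}\label{Phinorm}
\|\Phi_h\|\prec\mathcal N\,\omega_r(k_1)^{1/2}\omega_r(k_2)^{1/2},\qquad\mathcal N=g\,(g|r|\kappa)^{1/2}\,b_1/\rho .
\end{equation}

The function $r\mapsto\omega_r(k)$ is multiplicative. Since $(g,k')=1$, the Euler factors of $\sum_r\omega_r(k)r^{-1-\epsilon}$ are $O_\epsilon(1)$ for $p\mid gBk$. They are $1+O(p^{-1-\epsilon})$ for the other primes. Hence
\begin{equation}\label{omega}
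\sum_{0<|r|\le4R}\omega_r(k)/|r|\prec1 .
\end{equation}

\emph{Step 4: the archimedean factor.} The last factor in \eqref{kernel} is $e(\Omega'\cosh u)$, where
$$
u=\log\frac{c_2k_2^{1/2}}{c_1k_1^{1/2}},\qquad\Omega'=\frac{2B}{gr(k_1k_2)^{1/2}} .
$$
We have $|u|\le\eta$ and $|\Omega'|\asymp\Omega:=|B|/(g|r|K)$. Insert a smooth cutoff to $|u|\le2\eta$ and take the Fourier transform in $u$. By the second derivative test the transform is $O(\min(\eta,\Omega^{-1/2}))$. It is negligible at frequencies beyond $V=X^\epsilon(\eta^{-1}+\eta\Omega)$. We now use \eqref{Phinorm} and the inequality $2|xx'|\le|x|^2+|x'|^2$, and find that
$$
\mathcal B\prec\mathcal N\min(\eta,\Omega^{-1/2})\sum_\pm\sum_{\theta_1}\omega_r(k_1)\sum_{m_0\bmod P}\mathcal J_\pm(\theta_1,m_0),
$$
where
$$
\mathcal J_\pm(\theta_1,m_0)=\sum_{\theta_2:\,(l_1,l_2)=1}\int_{-V}^{V}\Big|\sum_{m\equiv m_0\ (P)}z_{\theta_1,m}\,c_1^{it}\,e\Big(\pm\frac{c_1'\theta_2}s\Big)\Big|^2dt .
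$$

\emph{Step 5: the additive large sieve.} When $m$ increases by $P$, the modulus $c_1$ increases by $gh_1|r|k_1\ge g|r|K$. At the same time $c_1'\theta_2/s$ changes by $\pm h_1l_1\xi_2^*/l_2$. The latter is a reduced fraction with denominator $l_2\le2K/(b\kappa)$, and each value modulo $1$ is taken by at most $b_0$ of the $\theta_2$. By Lemma \ref{LS},
$$
\mathcal B\prec\mathcal N\,b_0\Big((1+\eta\Omega^{1/2})\frac{K^2}{b^2\kappa^2}+\frac C{g|r|K}\Big)\sum_{v:\ gg'\mid c,\ \kappa\mid k}\omega_r(k)|z_v|^2 .
$$
Since $1\le\kappa\le2K/b$, the factor in front of the sum is
$$
\ll\frac g\rho\bigg(\frac{K^2}b\Big((g|r|)^{1/2}+\eta\Big(\frac{|B|}K\Big)^{1/2}\Big)+\frac{Cb^{1/2}}{(g|r|K)^{1/2}}\bigg).
$$
We sum over $0<|r|\le4R/g$ by \eqref{omega}, and over $g,g',h,\kappa$ by the divisor bound. As $MR/C=C$, the terms $r\ne0$ contribute to \eqref{poisson}
$$
\prec\frac C\rho\bigg(\frac{K^2}b\Big(R^{1/2}+\eta\Big(\frac{|B|}K\Big)^{1/2}\Big)+\frac{Cb^{1/2}}{(RK)^{1/2}}\bigg).
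$$
This proves the lemma.
\end{proof}

We now lengthen the sum over $n$. As far as possible we do this by a dilation, because a dilation also shrinks the numerator.

\begin{prop}\label{optimized}
Let $\Ff$ be a family with numerator $B$. Let $D$ and $G$ be positive divisors of $B$ such that $D$ is $y$-smooth, and such that $(D,ck)=1$ and $G\mid k$ for all members of $\Ff$. Put $C_*=C+\eta(|B|M/K)^{1/2}$. Then $\Lambda(\Ff,M)\prec\Lambda_*(C,M)$, where
$$
\Lambda_*(C,M)=MK^{1/2}+CM^{1/2}+(CC_*K^2)^{2/3}+CC_*^{1/2}K^{3/4}+C\Big(\frac{|B|K^3}{DG^2}\Big)^{1/2}.
$$
\end{prop}

\begin{proof}
Split $\Ff$ according to the value of $h=(\xi,k)$, which divides $B$. Replacing $(B,k,G)$ by $(B/h,k/h,G/(G,h))$ makes each part reduced and does not increase $\Lambda_*$. So we may assume that $\Ff$ is reduced. Split it further into families $\Ff_b$ of type $b$, where $G\mid b$ and $b\le2K$.

Let $M'\ge M$. Since $D$ is $y$-smooth, it has a divisor $q_0\le M'/M$ such that either $q_0=D$ or $q_0>M'/(yM)$. We have $S(d,n;c)=S(d\bar q_0,q_0n;c)$, and the pairs $(c,d\bar q_0)$ form a reduced family of type $b$ with numerator $B/q_0$. Lemma \ref{key}, with length $M'$, gives
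$$
\Lambda(\Ff_b,M)\prec M'+\frac{x_1}{M'^{1/2}}+x_2M'^{1/2}+\frac C{b\rho}\Big(\frac{|B|K^3}D\Big)^{1/2},
$$
where $x_1=CC_*K^2/(b\rho)$ and $x_2=C(b/K)^{1/2}/\rho$. With the choice $M'=\max(M,\min(x_1^{2/3},x_1/x_2))$, the first three terms are
$$
\ll M+x_2M^{1/2}+x_1^{2/3}+(x_1x_2)^{1/2}.
$$
It remains to sum over $b$, using $\sum_b1\prec K^{1/2}$, $\sum_bb^{-2/3}\prec1$ and $\sum_b\rho^{-1}\prec1$.
\end{proof}

\subsection{Proof of Theorem \ref{second}}

We return to \eqref{dual}, and fix $\nu$ and $n_1$. Write $n_1=n_fn'$ with $n_f\mid f$ and $n'\mid c'$, and put $f_1=f/n_f$ and $c_1=c'/n'$. By twisted multiplicativity,
$$
S\Big(\pm d,n_2;\frac c{n_1}\Big)=S(\pm d\bar c_1^2,n_2;f_1)\,S(\pm d\bar f^2,n_f^2n_2;c_1).
$$
We fix the class $x$ of $\pm d\bar c_1^2$ modulo $f_1$, so that the first factor becomes part of the coefficients. By \eqref{cong} and \eqref{eta}, the pairs $(c_1,\pm d\bar f^2)$, equipped with $|k|$, form a family with numerator $B$ or $-B$. Each of them comes from at most $n_1$ members of $\Ff_\nu$.

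The variable $n_f^2n_2$ is at most $M/n'^2$. We also have
$$
\Lambda_*(C/n',M/n'^2)\le\Lambda_*(C,M)/n',\qquad\sum_{x\bmod f_1}|S(x,n_2;f_1)|^2\le f_1^2 .
$$
Proposition \ref{optimized}, \eqref{Psi} and \eqref{RS} therefore give
$$
I'\prec f\Lambda_*(C,M)\sum_{n_1^2n_2\le M}\frac{|A(n_2,n_1)|^2}{n_1n_2}\int_0^\infty\Big|\Psi\Big(\frac{n_1^2n_2}\nu\Big)\Big|^2\frac{d\nu}\nu\prec fY\Lambda_*(C,M).
$$

By \eqref{ranges} and \eqref{ranges2},
$$
fY\ll Z/C\le Z^2/I_0,\qquad C_*^2K^4/C\prec QK_0^4,\qquad C_*^2K^3\prec Q^2K_0^3 .
$$
Recall that $N\le X^{3/2}$ and $M\prec Z^3/N$. Up to factors $X^\epsilon$, the first four terms of $\Lambda_*$ contribute at most
\begin{align*}
Z^5K_0^{1/2}/(NI_0)&\le X^{19/8}H^{9/4}/I_0,&Z^{5/2}N^{-1/2}&\le X^{9/8}H^{5/4},\\
ZQ^{1/3}K_0^{4/3}&=I_0,&ZQ^{1/2}K_0^{3/4}&\le X^{21/16}H^{-1/8}.
\end{align*}
Each of these is at most $I_0$, because $H\le X^{1/10}$.

Put $B_0=B/(DG^2)$. Since $Z^2=NH\ge I_0H$, the fifth term contributes at most
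$$
Z(B_0K_0^3)^{1/2}=X^{3/2}(B_0/Z)^{1/2}\le X^{7/6}H^{-1/6}B_0^{1/2}.
$$
In case (a) we have $B_0\le q$, which gives the term $q^{1/2}X^{23/20}$.

In cases (b) and (c), every prime $p\mid q$ outside $\mathcal P$ has $3v_p(G)>v_p(q)$, so $B_0\le q^{1/3}$. In case (c) this gives $X^{4/3}$. In case (b) we need $B_0\ll X^{3/10}$. If $\mathcal P=\{p\}$, then $B_0=1$. Otherwise $\delta=1$, so \eqref{delta} gives $q\ll X^{7/10}$ and hence $B_0\ll X^{7/30}$. This completes the proof. \qed

\subsection{Proof of the remaining statements}

Theorem \ref{main} follows from Theorem \ref{second} and Lemma \ref{recip}, with $\Sigma\asymp(qT/\Delta)^{2\vartheta-1+\epsilon}$. In case (a), the hypothesis gives $q\le(qU)^{3/10}$ for every $U\ge T/\Delta$, so the first term of Theorem \ref{second}(a) dominates.

Individual bounds follow from the moment by non-negativity, exactly as Theorem 1.1 of \cite{GHLN} follows from Theorem 1.2 there. For the first two bounds of Corollary \ref{subconv}, take $\ell=1$ and $\Delta=\min(T,(qT)^{3/23})$. The condition in (a) holds when $q\le T^{6/17}$.

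For the third bound, write $q=q_1q_2$ with $q^{1/7}/y\le q_2\le q^{1/7}$, and factor $\chi=\chi_1\chi_2$ accordingly. Apply Theorem \ref{main}(c) to $\chi_1$, with $\ell=q_2^2$ and $\Delta=T^{1/7}$. This moment contains the form $f\times\chi_2$ and the character $\chi'=\chi_2$, and it is $\ll y^{O(1)}(qT)^{8/7+\epsilon}$.

Finally, the approximate functional equation and Gallagher's large sieve \cite{Gallagher} give
$$
\sum_{q\le Q}\Ss(q,U)\ll(QU)^\epsilon\big(Q^2U+(QU)^{3/2}\big).
$$
Apply this to the powers of two $U\le2Q^{20}$. Outside a set of $O(Q^{1-\sigma+\epsilon})$ moduli we get $\Ss(q,U)\ll Q^\sigma(QU+Q^{1/2}U^{3/2})$ for all $U\le Q^{20}$. For larger $U$ the same bound holds by Theorem \ref{second}(a). If $T\le Q$, Lemma \ref{recip} then applies with $\Sigma\asymp Q^{1+\sigma}T/\Delta$. This proves Proposition \ref{almostall}. \qed

\end{document}
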